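# The Hardy–Littlewood conjecture on the natural boundary of Hecke's Dirichlet series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hardy and Littlewood conjectured in 1922 that $\sum(\{n\theta\}-\frac12)n^{-s}$ has its line of convergence as a natural boundary for every irrational $\theta$ that is not quadratic. We prove the conjecture. More generally, we find the exact domain of meromorphy of $\sum B_m(\{n\theta+\beta\})n^{-s}$ for every irrational $\theta$, real $\beta$ and $m\ge1$. We do the same for Beatty zeta functions and for irrational additive twists of cusp forms.

## 1. Introduction

Let $\theta$ be irrational, with convergents $p_n/q_n$ and type
$$\tau=\tau(\theta)=\limsup_{n\to\infty}\frac{\log q_{n+1}}{\log q_n}\in[1,\infty].$$
Let $B_m$ be the $m$-th Bernoulli polynomial, and write $e(x)=e^{2\pi ix}$. For $m\ge1$ and $\beta\in\mathbb R$ put
$$Z_m(s)=Z_m(s;\theta,\beta)=\sum_{n\ge1}\frac{B_m(\{n\theta+\beta\})}{n^s}\qquad(\operatorname{Re}s>1).$$
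Hecke's series is $Z_1(s;\theta,0)$.

Suppose $Z$ is holomorphic in $\operatorname{Re}s>\sigma$. The line $\operatorname{Re}s=\sigma$ is a *natural boundary* if $Z$ has no meromorphic continuation across any of its points. It is a *strong natural boundary* if
$$\lim_{\varepsilon\downarrow0}\int_J|Z(\sigma+\varepsilon+i\gamma)|\,d\gamma=\infty$$
for every nonempty bounded open interval $J$. A strong natural boundary is a natural boundary.

### Previous results

The following facts about Hecke's series come from work of Hecke, Hardy–Littlewood, Behnke and Ostrowski in 1922–24. See [He, HL1, HL3] and the account in [So, §3].

- The abscissa of convergence is $1-1/\tau$.
- If $\theta$ is quadratic, the series continues meromorphically to $\mathbb C$.
- If $\tau>1$, the line of convergence is a natural boundary.

Hardy and Littlewood also studied $Z_m(s;\theta,0)$ for $m>1$ [HL2].

The numbers with $\tau>1$ form a null set. Almost all real numbers have $\tau=1$, as do $e$ and, by Roth's theorem, all algebraic irrationals. Hardy and Littlewood [HL1] conjectured that the line of convergence is a natural boundary for $\tau=1$ as well, unless $\theta$ is quadratic.

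Sourmelidis [So, concluding remarks] records this conjecture as open in 2018, and I know of no later progress. (I rely on his account for its status. I could not consult the earlier note [Es], whose title refers to a conjecture of Hardy and Littlewood.) Following Banks [Ba], Sourmelidis transferred the classical results to Beatty zeta functions, again leaving the nonquadratic case $\tau=1$ open.

### New results

**Theorem A.** *Let $\theta$ be irrational, $\beta\in\mathbb R$ and $m\ge1$.*

*(a) $Z_m$ extends holomorphically to $\operatorname{Re}s>1-m/\tau$.*

*(b) If $\theta$ is quadratic and $\beta\in\mathbb Q(\theta)$, then $Z_m$ extends meromorphically to $\mathbb C$.*

*(c) In every other case, $\operatorname{Re}s=1-m/\tau$ is a natural boundary. It is a strong natural boundary if $\tau=1$.*

Part (c) is the main result. For $m=1$ and $\beta=0$ it proves the conjecture, in a stronger form. For example, the imaginary axis is a strong natural boundary of $\sum(\{n\sqrt[3]2\}-\frac12)n^{-s}$. It is also one for $\sum(\{n\sqrt2+\sqrt3\}-\frac12)n^{-s}$. I claim no novelty for (a) and (b), which are proved here to complete the classification.

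**Corollary B.** *Let $\alpha>1$ be irrational and $b\in\mathbb R$. Let $\zeta_{\alpha,b}(s)=\sum n^{-s}$, summed over the positive integers of the form $n=\lfloor j\alpha+b\rfloor$ with $j\in\mathbb Z$. If $\alpha$ is quadratic and $b\in\mathbb Q(\alpha)$, then $\zeta_{\alpha,b}$ extends meromorphically to $\mathbb C$. Otherwise it extends meromorphically to $\operatorname{Re}s>-1/\tau(\alpha)$, and across no point of the boundary line.*

**Theorem C.** *Let $f(z)=\sum_{n\ge1}c_ne(nz)$ be a nonzero holomorphic cusp form of integer weight $k\ge1$ for a finite-index subgroup $\Gamma\subset SL_2(\mathbb Z)$. Let $\theta$ be irrational. Then $D(s)=\sum c_ne(n\theta)n^{-s}$ extends holomorphically to $\operatorname{Re}s>k/2$. If $\theta$ is quadratic, $D$ extends meromorphically to $\mathbb C$. Otherwise $\operatorname{Re}s=k/2$ is a strong natural boundary.*

### Method

The key idea comes from Baladi, Marmi and Sauzin [BMS], who build on Breuer–Simon [BS] and Agmon [Ag]. Suppose the coefficients of a power series are the values of an observable along an orbit. Two limit orbits with the same future and different pasts then force a natural boundary, provided the observable distinguishes them.

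We write $Z_m$ as the Laplace transform of an observable along a diagonal flow on affine lattices. When $\theta$ is badly approximable, two limit orbits on one stable leaf play the role of the merging orbits of [BMS]. For other $\theta$ we normalise at large peaks, in the manner of Agmon.

## 2. Three analytic lemmas

For $h\in C_c^\infty(\mathbb R)$ put $\tilde h(t)=\int h(\gamma)e^{-i\gamma t}d\gamma$. A continuous function $\Psi$ of polynomial growth *has the gap $J$* if $\int\Psi\tilde h=0$ for all $h\in C_c^\infty(J)$.

**Lemma 1.** *If $\Psi$ has a gap and decays exponentially at $+\infty$ or at $-\infty$, then $\Psi=0$.*

*Proof.* By symmetry, assume $\Psi(t)\ll e^{-\eta t}$ for $t>0$, where $\eta>0$. Take $0\ne h_0\in C_c^\infty$ supported very near $0$. Then $\Psi_0=\Psi\tilde h_0$ is integrable, and its Fourier transform vanishes on an interval.

The function $\int\Psi_0(t)e^{-zt}dt$ is holomorphic in $-\eta<\operatorname{Re}z<0$ and continuous up to $\operatorname{Re}z=0$, where it vanishes on a segment. By Schwarz reflection it vanishes identically, so $\Psi_0=0$. The zeros of the entire function $\tilde h_0$ are isolated, so $\Psi=0$. ∎

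In the next two lemmas, $\Phi$ is continuous, $\Phi(t)\ll_Ae^{At}$ on $t\le0$ for every $A>0$, and $\Phi(t)\ll_\varepsilon e^{\varepsilon t}$ on $t\ge0$ for every $\varepsilon>0$. Its transform $L(z)=\int_{\mathbb R}\Phi(t)e^{-zt}dt$ is holomorphic in $\operatorname{Re}z>0$. By Fubini,
$$\int\Phi(T+t)e^{-\varepsilon(T+t)}\tilde h(t)\,dt=\int h(\gamma)e^{i\gamma T}L(\varepsilon+i\gamma)\,d\gamma.\tag{1}$$
If the imaginary axis is not a strong natural boundary, there are an interval $J$ and a sequence $\varepsilon_j\downarrow0$ with
$$\sup_j\int_J|L(\varepsilon_j+i\gamma)|\,d\gamma<\infty.\tag{2}$$

A *right limit* of $\Phi$ is a continuous pointwise limit of translates $\Phi(T_j+\cdot)$ with $T_j\to+\infty$. The next lemma is a continuous-time form of the Breuer–Simon theorem.

**Lemma 2.** *If $\Phi$ is bounded and (2) holds, then every right limit has the gap $J$.*

*Proof.* Fix $h\in C_c^\infty(J)$. Let $\nu$ be a weak-* limit point of the measures $h(\gamma)L(\varepsilon_j+i\gamma)d\gamma$. By (1),
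$$I(T):=\int\Phi(T+t)\tilde h(t)\,dt=\int e^{i\gamma T}d\nu(\gamma).$$
By dominated convergence, $I(T)\to0$ as $T\to-\infty$.

Rajchman's theorem says that if the Fourier transform of a finite complex measure $\nu$ tends to $0$ at one end, then it does so at the other. (By trigonometric approximation, the property passes to $g\nu$ for all $g\in L^1(|\nu|)$. It therefore passes to $|\nu|$, whose transform is conjugate-symmetric, and back to $\nu$.) So $I(T_j)\to0$, and dominated convergence finishes the proof. ∎

**Lemma 3.** *Suppose $L$ continues holomorphically across a point of $i\mathbb R$. Then there are an interval $J$ and $c>0$ such that*
$$\int\Phi(t)e^{-(t-T)^2/T}e^{-i\gamma t}dt\ll e^{-cT}\qquad(\gamma\in J,\ T\ge1).$$

*Proof.* Choose $J$ and $0<r<1$ so that $L(z+i\gamma)$ is holomorphic and uniformly bounded for $|z|\le2r$ and $\gamma\in J$. Put $d=r^2/8$. By the Gaussian integral and Fubini, the left side equals
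$$\frac1i\sqrt{\frac T{4\pi}}\int_{\operatorname{Re}z=d}L(z+i\gamma)e^{T(z+z^2/4)}dz.$$
Replace the segment $[d-ir,d+ir]$ by the other three sides of the rectangle $[-d,d]+i[-r,r]$. On the new contour $L$ is bounded, and $\operatorname{Re}(z+z^2/4)\le-c'(1+|\operatorname{Im}z|^2)$ for some $c'>0$. ∎

## 3. Limit orbits with the same future

Let $\mathcal G$ be a Lie group, $\Gamma$ a discrete subgroup and $g_t$ a one-parameter subgroup. Write $h^t=g_thg_{-t}$. Let $U,V$ be closed subgroups, normalised by $g_t$ and identified with Euclidean vector spaces. Assume that:

- $(s,u,v)\mapsto g_suv$ is a local diffeomorphism $\mathbb R\times U\times V\to\mathcal G$ at $(0,1,1)$;
- $\|u^t\|\le e^{-t}\|u\|$ and $\|v^{-t}\|\le e^{-t}\|v\|$ for $u\in U$, $v\in V$ and $t\ge0$.

The next lemma is a version for flows of the classical fact that infinite expansive systems have asymptotic pairs.

**Lemma 4.** *Suppose the forward orbit of $P_0\in\mathcal G/\Gamma$ is relatively compact, with $\omega$-limit set $\Omega$. Then at least one of the following holds.*

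*(i) There are $P\in\Omega$ and $1\ne u\in U$ with $uP\in\Omega$.*

*(ii) $P_0=uP_1$, where $u\in U$ and $g_\ell P_1=P_1$ for some $\ell>0$.*

*Proof.* The set $\Omega$ is nonempty, compact and invariant. Assume that (i) fails.

*Step 1: $\Omega$ contains a periodic point.* Any orbit in $\Omega$ has arbitrarily close returns. After absorbing small time shifts, we get $Q_j\in\Omega$ and $\ell_j\ge1$ with
$$g_{\ell_j}Q_j=u_jv_jQ_j,\qquad u_j,v_j\to1.$$
Suppose $u_j\ne1$ infinitely often, and choose $r_j>0$ with $\|u_j^{-r_j}\|=1$. Both $g_{-r_j}Q_j$ and $u_j^{-r_j}v_j^{-r_j}g_{-r_j}Q_j$ lie in $\Omega$, and $v_j^{-r_j}\to1$. A subsequential limit gives (i), a contradiction.

Hence $g_\ell Q'=vQ'$ for some $Q'\in\Omega$, $\ell\ge1$ and $v\in V$. Conjugation by $g_\ell$ is an expanding linear map of $V$, so the equation $v_0^\ell v=v_0$ has a solution $v_0\in V$. Then $Q=v_0Q'$ satisfies $g_\ell Q=Q$. Also $g_{-n\ell}Q'\to Q$, so $Q\in\Omega$.

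*Step 2.* Choose $T_j\to\infty$ with $g_{T_j}P_0=u_jv_jQ$ and $u_j,v_j\to1$. Suppose $\|u_j^{-T_j}\|\to\infty$ along a subsequence. With $r_j$ as above, we then have $T_j-r_j\to\infty$. Taking limits in
$$g_{T_j-r_j}P_0=u_j^{-r_j}v_j^{-r_j}g_{-r_j}Q$$
again gives (i). So $u_j^{-T_j}$ is bounded. Taking limits in $P_0=u_j^{-T_j}v_j^{-T_j}g_{-T_j}Q$ gives (ii). ∎

## 4. The series as an observable along a flow

Fix an integer $N\ge m+5$. Implied constants may depend on $\theta,\beta,m,N$. For $\operatorname{Re}w>0$ put
$$K_w(\eta)=\frac{(2\pi)^N}{(N-1)!}\max(\eta,0)^{N-1}e^{-2\pi w\eta},$$
so that $\int K_w(\eta)e(-y\eta)\,d\eta=(w+iy)^{-N}$. Define
$$G(w)=-\frac1{m!}\sum_{n\ge1}B_m(\{n\theta+\beta\})K_w(n),\qquad\Phi(t)=e^{(m-N)t}G(e^{-t}).$$
Then $\Phi$ decays faster than any exponential at $-\infty$, and $\Phi(t)\ll e^{mt}$. For $\operatorname{Re}z>m$, termwise integration gives
$$L(z)=\int\Phi(t)e^{-zt}dt=C(2\pi)^{-z}\,\Gamma(z+N-m)\,Z_m(z+1-m),\qquad C\ne0.\tag{3}$$
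The factor in front of $Z_m$ is holomorphic and nonzero in $\operatorname{Re}z>-5$. It therefore suffices to prove Theorem A for $L$, with the boundary line
$$\operatorname{Re}z=\kappa:=m(1-1/\tau).$$

### The flow

Consider pairs $P=(\Lambda,\chi)$, where $\Lambda\subset\mathbb R^2$ is a lattice of covolume one and $\chi$ is a unitary character of $\Lambda$. Such a pair is determined by
$$P^*=\{(\xi,\eta):e(x\xi+y\eta)=\chi(x,y)\text{ for all }(x,y)\in\Lambda\},$$
which is a coset of the dual lattice. This identifies the space of pairs with $(SL_2(\mathbb R)\ltimes\mathbb R^2)/(SL_2(\mathbb Z)\ltimes\mathbb Z^2)$. On $P^*$ define
$$g_t(\xi,\eta)=(e^t\xi,e^{-t}\eta),\qquad u_{a,b}(\xi,\eta)=(\xi,\eta+b-a\xi).$$
In terms of $(\Lambda,\chi)$:

- $g_t$ moves $(x,y)$ to $(e^{-t}x,e^ty)$ and keeps its character value;
- $u_{a,b}$ moves $(x,y)$ to $(x+ay,y)$ and multiplies its character value by $e(by)$.

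We have $u_{a,b}^t=u_{ae^{-2t},\,be^{-t}}$. So the assumptions of §3 hold, with $U=\{u_{a,b}\}$ and with $V$ obtained by exchanging $\xi$ and $\eta$.

Our starting point $P_0=(\Lambda_0,\chi_0)$ is
$$\Lambda_0=\{(k,l-k\theta):k,l\in\mathbb Z\},\qquad\chi_0(k,l-k\theta)=e(k\beta).$$
Thus $P_0^*=\{(n\theta+\beta+j,\,n):j,n\in\mathbb Z\}$.

Let $\lambda$ be the length of a shortest nonzero vector of $\Lambda$, and put $\mu(\Lambda)=1+1/\lambda$. Then $\lambda\le2$, and $\Lambda$ lies on parallel lines $1/\lambda$ apart, with spacing $\lambda$ on each line. So every unit square contains $O(\mu(\Lambda))$ lattice points. The same holds for the dual lattice, which is a rotation of $\Lambda$. Hence, over any translate of either lattice,
$$\sum(1+|x|)^{-2}(1+|y|)^{-2}\ll\mu(\Lambda).\tag{4}$$

### The observable

For $m=1$ the natural lattice sum converges only conditionally. We avoid this by a splitting of Ewald type.

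Fix a function $\psi$ supported in $[0,1]$, smooth away from $0$, equal to $\xi^{m-1}/(m-1)!$ on $[0,\frac12]$, and of integral zero. Then $\psi^{(m)}$ differs from the Dirac mass at $0$ by a function in $C_c^\infty$. Hence
$$\int\psi(\xi)e(-x\xi)\,d\xi=\frac{1-\rho(x)}{(2\pi ix)^m},$$
where $\rho$ is a Schwartz function with $\rho(0)=1$. For all $R>0$ and all real $\xi$,
$$-\frac{B_m(\{\xi\})}{m!}=\sum_{k\ne0}\frac{\rho(k/R)e(k\xi)}{(2\pi ik)^m}+R^{1-m}\sum_{j\in\mathbb Z}\psi(R(\xi+j)).\tag{5}$$
Indeed, both sides are right-continuous and have the same Fourier coefficients.

Define $F=F_1+F_2$ by
$$F_1(P,w)=\sum_{\substack{(x,y)\in\Lambda\\x\ne0}}\frac{\chi(x,y)\rho(x)}{(2\pi ix)^m(w+iy)^N},\qquad F_2(P,w)=\sum_{(\xi,\eta)\in P^*}\psi(\xi)K_w(\eta).$$
Both sums converge absolutely for every pair used below. We claim that
$$e^{(m-N)t}G(e^{-t}w)=F(g_tP_0,w),\qquad\text{so that}\qquad\Phi(t)=F(g_tP_0,1).\tag{6}$$
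To see this, insert (5) with $R=e^t$ into $G(w/R)$. The first part gives $R^{N-m}F_1$, by Poisson summation in the form
$$\sum_ne(nk\theta)K_{w/R}(n)=R^N\sum_l\bigl(w+iR(l-k\theta)\bigr)^{-N}.$$
The second gives $R^{N-m}F_2$, because $K_{w/R}(n)=R^{N-1}K_w(n/R)$.

## 5. Growth, and unbounded partial quotients

Put
$$\delta_n=p_n-q_n\theta,\qquad t_n=-\log|\delta_n|,\qquad A_n=\frac1{q_n|\delta_n|}\ge1.$$
We use the standard inequalities $q_{n+1}<e^{t_n}<2q_{n+1}$, $q_{n+2}\ge2q_n$, $t_{n+1}>t_n$ and $t_{n+2}\ge t_n+\log2$. They give
$$\kappa=\limsup_{n\to\infty}\frac{m\log A_n}{t_n}.$$
The number $\theta$ is badly approximable exactly when $A_n$ is bounded.

At time $t_n+t$, the vector $(q_n,\delta_n)\in\Lambda_0$ has moved to $(e^{-t}/A_n,\pm e^t)$, where the sign is that of $\delta_n$. Its nonzero multiples contribute $A_n^mS_n(t)$ to $\Phi(t_n+t)$, where
$$S_n(t)=e^{mt}\sum_{j\ne0}\frac{e(jq_n\beta)\,\rho(je^{-t}/A_n)}{(2\pi ij)^m(1\pm ije^t)^N}.$$
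Let $W(t)=(1+|t|)e^{mt}$ for $t\le0$, and $W(t)=e^{-t}$ for $t\ge0$. The bounds $\rho(x)\ll1$ and $\rho(x)\ll1/|x|$ give, respectively,
$$S_n(t)\ll W(t),\qquad A_n^mS_n(t-t_n)\ll(e^t/q_n)^{m+1}.\tag{7}$$
Call $n$ a *record* if $A_n\ge A_i$ for all $i<n$.

**Lemma 5.** *For all real $t$,*
$$\Phi(t)\ll1+\sum_nA_n^mW(t-t_n).\tag{8}$$
*For all records $n$ and all real $t$,*
$$A_n^{-m}\Phi(t_n+t)=S_n(t)+O\bigl(A_n^{-1}e^{(m+1)|t|}\bigr).\tag{9}$$

*Proof.* Consider a vector $(x,y)\in g_t\Lambda_0$ with $x\ne0$ that does not come from a multiple of any $(q_n,\delta_n)$. By Legendre's theorem on convergents, $|xy|\ge\frac12$. So its term in $F_1$ is $O(|\rho(x)|(1+|y|)^{m-N})$. Applying (4) to these terms and to $F_2$ gives
$$\Phi(t)=\sum_nA_n^mS_n(t-t_n)+O\bigl(\mu(g_t\Lambda_0)\bigr).\tag{10}$$

For (8) we may assume $t\ge0$. Suppose a shortest vector $(x,y)$ of $g_t\Lambda_0$ has length $\lambda<1$. Then $x\ne0$ and $|xy|<\frac12$, so it comes from some $\pm(q_n,\delta_n)$, and $t<t_n$. Thus
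$$1/\lambda\le|x|^{-m}\le A_n^mW(t-t_n).$$
Now (7) and (10) give (8).

For (9), note that $g_{t_n}\Lambda_0$ has a primitive vector with length in $[1,\sqrt2]$. Since the covolume is one, all its nonzero vectors have length at least $1/\sqrt2$. Hence $\mu(g_{t_n+t}\Lambda_0)\ll e^{|t|}$.

Apply (10) at time $t_n+t$. By (7), the indices $i>n$ contribute
$$\ll\sum_{i>n}(e^{t_n+t}/q_i)^{m+1}\ll e^{(m+1)t}.$$
Since $n$ is a record and $W(t)\ll e^{-t}$ on $\mathbb R$, the indices $i<n$ contribute
$$\ll A_n^me^{-t}\sum_{i<n}e^{t_i-t_n}\ll A_n^me^{-t}q_n|\delta_n|=A_n^{m-1}e^{-t}.$$
This proves (9). ∎

**Proof of Theorem A(a).** Suppose $\kappa+\varepsilon<m$. Inserting $A_n^m\ll e^{(\kappa+\varepsilon)t_n}$ in (8) gives
$$\Phi(t)\ll_\varepsilon e^{(\kappa+\varepsilon)t}\qquad(t\ge0).\tag{11}$$
If $\kappa=m$, then (11) follows from $\Phi(t)\ll e^{mt}$. So (11) holds for every $\varepsilon>0$, and $L$ is holomorphic in $\operatorname{Re}z>\kappa$. ∎

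**Proof of Theorem A(c) when $A_n$ is unbounded.** Take any sequence of records with $A_n\to\infty$. Along a subsequence, $e(q_n\beta)$ tends to some $\omega$ with $|\omega|=1$, and the sign of $\delta_n$ is constant. By (9) and dominated convergence,
$$A_n^{-m}\Phi(t_n+t)\longrightarrow S(t)=e^{(m-N)t}\sum_{j\ne0}\frac{\omega^j}{(2\pi ij)^m(e^{-t}\pm ij)^N}.\tag{12}$$
The sum is a meromorphic function of $e^{-t}$ with a pole at $i$, so $S\ne0$. Also $S\ll W$. By Lemma 1, the function $S(t)e^{-\kappa t}$ has no gap. We contradict this in each of two cases.

*Case $\tau=1$, so $\kappa=0$.* Suppose (2) holds. For $\varepsilon=\varepsilon_j\le\frac12$, choose $n$ to maximise $A_n^me^{-\varepsilon t_n}$, and call the maximum $M_j$. It exists because $\log A_n=o(t_n)$. The index $n$ is a record. Since $A_n$ is unbounded, $M_j\to\infty$, and so $A_n\to\infty$ along these indices. Put
$$\Psi_j(t)=M_j^{-1}\Phi(t_n+t)e^{-\varepsilon(t_n+t)}=A_n^{-m}\Phi(t_n+t)e^{-\varepsilon t}.$$
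The sums $\sum_iW(t-t_i)e^{-\varepsilon(t-t_i)}$ are bounded uniformly in $t\in\mathbb R$ and $0<\varepsilon\le\frac12$. So (8) and the decay of $\Phi$ at $-\infty$ show that the $\Psi_j$ are uniformly bounded.

By (12), a subsequence of $\Psi_j$ converges pointwise to $S$. By (1) and (2), $\int\Psi_j\tilde h\ll1/M_j\to0$ for every $h\in C_c^\infty(J)$. Hence $S$ has the gap $J$, a contradiction.

*Case $\tau>1$, so $0<\kappa\le m$.* Suppose $L$ continues meromorphically across a point of $\operatorname{Re}z=\kappa$. It then continues holomorphically across a nearby point.

Choose indices $n\to\infty$ with $m\log A_n/t_n\to\kappa$. We may take them to be records, since replacing $n$ by an index $i\le n$ maximising $A_i$ cannot decrease this ratio. With $T=t_n$, put
$$\Psi_n(t)=A_n^{-m}\Phi(T+t)e^{-\kappa t}e^{-t^2/T}.$$
Note that $A_n^{-m}e^{\kappa T}=e^{o(T)}$.

If $|t|\le\log A_n/(2m+1)$, then (9) gives $\Psi_n(t)\ll1+|t|$. For other $t$ we have $|t|\ge cT$ with a fixed $c>0$. There (11) gives
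$$\Psi_n(t)\ll e^{2\varepsilon T+\varepsilon|t|-c|t|}\ll1$$
for a small fixed $\varepsilon$. So $\Psi_n(t)\ll1+|t|$ everywhere, and a subsequence converges pointwise to $S(t)e^{-\kappa t}$.

Apply Lemma 3 to $\Phi(t)e^{-\kappa t}$. It shows that $\int\Psi_n(t)e^{-i\gamma t}dt\to0$ uniformly for $\gamma$ in some interval. Hence $S(t)e^{-\kappa t}$ has a gap, a contradiction. ∎

## 6. Badly approximable numbers

Now suppose $A_n$ is bounded, so $\kappa=0$. There is $c>0$ such that $|xy|\ge c$ for all $(x,y)\in g_t\Lambda_0$ with $x\ne0$. The nonzero vectors with $x=0$ have length at least $e^t$.

By Mahler's compactness criterion, the forward orbit of $P_0$ is relatively compact. Let $\Omega$ be its $\omega$-limit set. Every $(\Lambda,\chi)\in\Omega$ satisfies
$$|xy|\ge c\quad\text{for all }(x,y)\in\Lambda\setminus\{0\}.\tag{13}$$

On $\Omega$ and on the forward orbit we may use $|x|^{-1}\le|y|/c$ in $F_1$. So the term of $F_1$ or $F_2$ at a point $v$ is $O((1+|v|)^{-3})$, locally uniformly in $w$. Hence $F$ is bounded on these sets, locally uniformly in $w$. In particular $\Phi$ is bounded.

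The next lemma attaches a right limit to each point of $\Omega$ and recovers the lattice data from it.

**Lemma 6.** *For each $P=(\Lambda,\chi)\in\Omega$ there is a holomorphic function $H_P$ on $\operatorname{Re}w>0$ with the following properties.*

*(a) $\Psi_P(t)=e^{(m-N)t}H_P(e^{-t})$ is a right limit of $\Phi$.*

*(b) Uniformly for $t\ge0$ and $\operatorname{Re}w=1$,*
$$e^{(m-N)t}H_P(e^{-t}w)=F(g_tP,w)+O_P(e^{-t}).$$

*(c) For every nonzero $(x_0,y_0)\in\Lambda$,*
$$\lim_{t\to\infty}e^{-Nt}H_P(e^{-t}-iy_0)=\frac{\chi(x_0,y_0)}{(2\pi ix_0)^m}.$$

*Proof.* Choose $T_j\to\infty$ with $P_j=g_{T_j}P_0\to P$. By Montel's theorem we may assume that $F(P_j,\cdot)$ converges locally uniformly to a function $H_P$. By (6), for all real $t$,
$$e^{(m-N)t}H_P(e^{-t}w)=\lim_jF(g_tP_j,w).$$
Taking $w=1$ gives (a).

For (b), write $P_j=h_jP$ with group elements $h_j\to1$. This matches the terms of $F(g_tP_j,w)$ with those of $F(g_tP,w)$. The bound $O((1+|v|)^{-3})$ allows dominated convergence.

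By (13), every term of $F_1$ converges to its counterpart. So does every term of $F_2$, except possibly at points of $P^*$ with $\xi=0$, where $\psi$ may jump. The dual lattice also satisfies (13), so there is at most one such point $(0,\eta_0)$. It causes an error $O(|K_w(e^{-t}\eta_0)|)=O_P(e^{-t})$. This proves (b).

For (c), apply (b) with $w=1-ie^ty_0$ and multiply by $e^{-mt}$. Since $|K_w|=K_1$, the sum $F_2$ stays bounded. Hence
$$e^{-Nt}H_P(e^{-t}-iy_0)=\sum_{(x,y)\in\Lambda\setminus\{0\}}\frac{\chi(x,y)\rho(e^{-t}x)}{(2\pi ix)^m\bigl(1+ie^t(y-y_0)\bigr)^N}+o(1).$$
The terms with $|x|>R$ contribute $O(R^{-m})$ uniformly in $t$, by (4) for a translate of $g_t\Lambda$.

The terms with $|x|\le R$ are $O(|y|^m(1+|y-y_0|)^{-N})$, which is summable over this strip. By (13), the only lattice point with $y=y_0$ is $(x_0,y_0)$. Its term tends to the stated limit, and every other term tends to $0$. Let $t\to\infty$ and then $R\to\infty$. ∎

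**Lemma 7.** *If $P$ and $P'=u_{a,b}P$ both lie in $\Omega$, then $\Psi_P(t)-\Psi_{P'}(t)=O(e^{-t})$ as $t\to+\infty$.*

*Proof.* By Lemma 6(b), it suffices to compare $F(\cdot,1)$ at $g_tP$ and at $g_tP'=u_{ae^{-2t},\,be^{-t}}\,g_tP$. Constants here may depend on $a$ and $b$.

Let $(x,y)$ be a nonzero vector of $g_t\Lambda$, and put $x'=x+ae^{-2t}y$. By (13), both $|x|^{-1}$ and $|x'|^{-1}$ are at most $|y|/c$. Therefore
$$|x^{-m}-x'^{-m}|\ll e^{-2t}|y|^{m+2}.$$
We also have $|e(be^{-t}y)-1|\ll e^{-t}|y|$ and, since $\rho$ is Schwartz,
$$|\rho(x)-\rho(x')|\ll e^{-2t}(1+|x|)^{-2}(1+|y|)^3.$$
So corresponding terms of $F_1$ differ by $O\bigl(e^{-t}(1+|x|)^{-2}(1+|y|)^{m+3-N}\bigr)$. Since $N\ge m+5$, (4) bounds the total by $O(e^{-t})$.

In $F_2$ the coordinate $\xi$ is unchanged, so the jump of $\psi$ plays no role. On the support of $\psi$, the coordinate $\eta$ moves by $O(e^{-t})$. The derivative $K_1'$ decays exponentially, so (4) again gives $O(e^{-t})$. ∎

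**Proof of Theorem A(c) when $A_n$ is bounded.** Suppose (2) holds. We show that $\theta$ is quadratic and $\beta\in\mathbb Q(\theta)$. Apply Lemma 4.

Suppose first that $P$ and $P'=u_{a,b}P$ lie in $\Omega$, with $(a,b)\ne(0,0)$. The difference $\Psi_P-\Psi_{P'}$ has a gap by Lemma 2, and it decays exponentially by Lemma 7. By Lemma 1 it vanishes. Hence $H_P=H_{P'}$, and Lemma 6(c) gives
$$x^{-m}=e(by)(x+ay)^{-m}\qquad\text{for all }(x,y)\in\Lambda\setminus\{0\}.$$
Taking absolute values gives $ay(2x+ay)=0$ on $\Lambda$. A lattice is not contained in two lines, so $a=0$. Then $e(by)=1$ on $\Lambda$. By (13), $\Lambda$ projects injectively, hence densely, to the $y$-axis. So $b=0$, a contradiction.

Therefore $P_0=u_{a,b}P_1$, where $P_1=(\Lambda_1,\chi_1)$ is fixed by some $g_\ell$ with $\ell>0$. The coordinate $y$ identifies both $\Lambda_0$ and $\Lambda_1$ with $M=\mathbb Z+\mathbb Z\theta$. With $E=e^\ell>1$, we get
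$$EM=M,\qquad\chi_1(Ey)=\chi_1(y),\qquad\chi_0(y)=\chi_1(y)e(by).$$
The first equation shows that $E\in M\setminus\mathbb Z$. Then $E\theta\in M$ is a quadratic equation for $\theta$.

The character $\chi_1$ is trivial on $(E-1)M$, which has some finite index $d$ in $M$. So $\chi_0(y)^d=e(dby)$. Taking $y=1$ gives $db\in\mathbb Z$. Taking $y=-\theta$ gives $d\beta+db\theta\in\mathbb Z$. Hence $\beta\in\mathbb Q(\theta)$. ∎

This completes the proof of Theorem A(c), and so of the conjecture.

**Proof of Theorem A(b).** Let a prime now denote Galois conjugation in $\mathbb Q(\theta)$. Write $\beta=r_0+r_1\theta$ with $r_0,r_1\in\mathbb Q$. Put $a=-1/(\theta-\theta')$ and $b=-r_1$. Then $P_0=u_{a,b}P_1$, where
$$\Lambda_1=\Bigl\{\Bigl(\frac{y'}{\theta-\theta'},\,y\Bigr):y\in M\Bigr\},\qquad\chi_1(l-k\theta)=e(kr_0+lr_1).$$
This lattice satisfies (13) for some $c>0$, and $\chi_1$ has finite order. Choose a unit $E>1$ of norm one with $EM=M$. Some power of $E$ fixes $\chi_1$, so $g_\ell P_1=P_1$ for some $\ell>0$.

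Fix an integer $d\ge1$, and take $N\ge m+4d+5$. We expand
$$\Phi(t)=F(u_{a\delta^2,\,b\delta}\,g_tP_1,1),\qquad\delta=e^{-t},$$
in powers of $\delta$, holding $g_tP_1$ fixed. For $F_2$, Taylor's formula applies directly, because $K_1\in C^{N-2}$ has exponentially decaying derivatives.

Index $F_1$ by $(x,y)\in g_t\Lambda_1\setminus\{0\}$. By (4), the terms with $|y|>e^{t/2}$ contribute $O(e^{-dt})$. For the other terms and large $t$, we have $|a\delta^2y|\le|x|/2$ whenever $0\le\delta\le e^{-t}$. On this range
$$\partial_\delta^j\Bigl[\frac{e(b\delta y)\rho(x+a\delta^2y)}{(x+a\delta^2y)^m}\Bigr]\ll(1+|x|)^{-2}(1+|y|)^{m+2j}\qquad(0\le j\le d).$$
Apply Taylor's formula, and then extend each coefficient sum to all $y$. By (4), both steps cost $O(e^{-dt})$. Thus
$$\Phi(t)=\sum_{j<d}e^{-jt}\varphi_j(t)+O(e^{-dt}),$$
where each $\varphi_j(t)$ is bounded and depends only on $g_tP_1$. So $\varphi_j$ is $\ell$-periodic, and
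$$\int_0^\infty\varphi_j(t)e^{-(z+j)t}dt=\frac1{1-e^{-(z+j)\ell}}\int_0^\ell\varphi_j(t)e^{-(z+j)t}dt$$
is meromorphic in $\mathbb C$. By (3), $Z_m$ is meromorphic in $\operatorname{Re}s>1-m-d$. Since $d$ is arbitrary, (b) follows. ∎

## 7. Proof of Corollary B

Put $c_n=B_1(\{(b-n)/\alpha\})$ and $Z(s)=Z_1(s;-1/\alpha,b/\alpha)$. The indicator function of the Beatty sequence is
$$\Bigl\lfloor\frac{b-n}\alpha\Bigr\rfloor-\Bigl\lfloor\frac{b-n-1}\alpha\Bigr\rfloor=\frac1\alpha+c_{n+1}-c_n.$$
As in [So], summation by parts and the binomial series give
$$\zeta_{\alpha,b}(s)=\frac{\zeta(s)}\alpha-c_1+\sum_{j\ge1}\frac{s(s+1)\cdots(s+j-1)}{j!}\bigl(Z(s+j)-c_1\bigr).$$
On compact sets, $Z(s+j)-c_1=O(2^{-j})$ for large $j$. So the tail of the series converges locally uniformly in $\mathbb C$.

We have $\tau(-1/\alpha)=\tau(\alpha)=\tau$. By Theorem A(a), the terms with $j\ge2$ are holomorphic in $\operatorname{Re}s>-1-1/\tau$. In that half-plane, $\zeta_{\alpha,b}(s)$ therefore continues meromorphically exactly where $sZ(s+1)$ does. If $\alpha$ is quadratic and $b\in\mathbb Q(\alpha)$, every term is meromorphic in $\mathbb C$ by Theorem A(b). Otherwise Theorem A(a) and (c) give the claim. ∎

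## 8. Proof of Theorem C

Let $f|g$ denote the usual weight-$k$ action of $SL_2(\mathbb R)$. The function $\mathcal F(g)=(f|g)(i)$ is smooth and bounded on $\Gamma\backslash SL_2(\mathbb R)$. Put
$$a_t=\begin{pmatrix}e^{-t/2}&0\\0&e^{t/2}\end{pmatrix},\qquad u_c=\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad n_\theta=\begin{pmatrix}1&\theta\\0&1\end{pmatrix}.$$
Then $u_ca_t=a_tu_{ce^{-t}}$. By inversion, Lemma 4 applies to right multiplication by $a_t$, with $U=\{u_c\}$. In this section let
$$\Phi(t)=\mathcal F(n_\theta a_t)=e^{-kt/2}f(\theta+ie^{-t}).$$
Its transform is $L(z)=(2\pi)^{-s}\Gamma(s)D(s)$ with $s=z+k/2$. Since $\Phi$ is bounded and decays faster than any exponential at $-\infty$, $D$ is holomorphic in $\operatorname{Re}s>k/2$.

Suppose (2) holds. We show that $\theta$ is quadratic.

*Suppose $A_n$ is unbounded.* Choose $\sigma_n\in SL_2(\mathbb Z)$ with first column $(p_n,q_n)^T$. With $Y=e^{-t}$, the identity $f=(f|\sigma_n)|\sigma_n^{-1}$ gives
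$$\Phi(2t_n+t)=\pm\frac{Y^{k/2}}{(1-iq_n\delta_nY)^k}\,(f|\sigma_n)\Bigl(\sigma_n^{-1}\theta+\frac{iY}{1-iq_n\delta_nY}\Bigr).$$
There are only finitely many forms $f|\sigma_n$, and each is a nonzero periodic cusp form. Along a subsequence with $q_n\delta_n\to0$, we get a right limit $\pm e^{-kt/2}f_1(x+ie^{-t})$, where $f_1$ is one of these forms and $x$ is real. This limit is nonzero and decays exponentially at $-\infty$, contradicting Lemmas 1 and 2.

*So $A_n$ is bounded.* By Mahler's criterion, the forward orbit of $\Gamma n_\theta$ is relatively compact. Suppose case (i) of Lemma 4 holds, with $\Gamma g,\Gamma gu_c\in\Omega$ and $c\ne0$. The right limits $\mathcal F(ga_t)$ and $\mathcal F(ga_tu_{ce^{-t}})$ differ by $O(e^{-t})$ as $t\to\infty$. By Lemmas 1 and 2 they coincide. So $f|g=f|gu_c$ on the imaginary axis, and hence everywhere.

Let $\Sigma\supset\Gamma$ be the stabiliser of $f$, a closed subgroup of $SL_2(\mathbb R)$. For $t\ge0$ choose $h_t\in\Gamma ga_t$ in a fixed compact set. The elements $h_tu_{ce^{-t}}h_t^{-1}$ are $\Gamma$-conjugate to $gu_cg^{-1}\in\Sigma$. They are nontrivial and tend to $1$, so $\Sigma$ has a nonzero Lie algebra.

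This algebra is invariant under the Zariski-dense group $\Gamma$, so it is all of $\mathfrak{sl}_2(\mathbb R)$. Then $f$ is invariant under all real translations, which forces $f=0$, a contradiction.

Hence case (ii) holds: $n_\theta=gu_c$ with $ga_\ell g^{-1}\in\Gamma$ for some $\ell>0$. This hyperbolic element fixes $g\cdot0=\theta$, so $\theta$ is quadratic.

Conversely, let $\theta$ be quadratic. Choose $c$ so that $g=n_\theta u_c^{-1}$ sends $\infty$ to the conjugate of $\theta$. The group $\Gamma$ contains a hyperbolic element of positive trace fixing both points, so $t\mapsto\Gamma ga_t$ is periodic. Taylor's formula expands $\Phi(t)=\mathcal F(ga_tu_{ce^{-t}})$ to every order in $e^{-t}$, with periodic coefficients. Meromorphic continuation follows as in Theorem A(b). ∎
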